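\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainA}{Main Theorem A}
\newtheorem*{mainB}{Main Theorem B}
\newtheorem*{keyobs}{Key Observation}
\newtheorem*{organ}{Organization}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
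\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title{The stratification of the moduli of Fano varieties by K\"ahler--Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the level sets of the $H$-invariant form a $\Theta$-stratification of the moduli stack of all $\Q$-Fano varieties. The categorical moduli space of each stratum is a moduli space of possibly singular K\"ahler--Ricci solitons, and the limit of the K\"ahler--Ricci flow depends algebraically on the initial manifold along each stratum. Singular solitons cannot be avoided, even in Picard number one: we construct deformation classes of Fano manifolds of Picard number one in which no member admits a K\"ahler--Ricci soliton and every flow has a singular limit. This answers a question of Inoue.
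\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper determines in what sense K\"ahler--Ricci solitons classify all Fano varieties. We first explain where the problem comes from.

Isotrivial degenerations prevent Fano manifolds from having a separated moduli space. The K\"ahler--Einstein ones do have one, and Odaka and Okada \cite{OO} conjectured that every Fano manifold of Picard number one is K-semistable. Fujita \cite{Fuj} and Delcroix \cite{Del} found counterexamples. Inoue \cite{Ino} then constructed a larger moduli space, parametrizing Fano manifolds with K\"ahler--Ricci solitons, which contains Delcroix's examples. In \cite[\S 5.2.2]{Ino} he raised two problems on its reach. The first asks whether some Fano manifold of Picard number one is still left out. The second asks for a Harder--Narasimhan theory attaching a soliton to an arbitrary $\Q$-Fano variety.

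For one variety at a time, the second problem has been solved. After the analytic work \cite{CSW, DS}, Han--Li \cite{HL} and Blum--Liu--Xu--Zhuang \cite{BLXZ} proved that a $\Q$-Fano variety $X$ has a unique \emph{optimal degeneration} to a K-semistable pair $(X_0,\xi)$. It minimizes the $H$-functional, whose minimum we denote by $h(X)$. The pair degenerates further to a unique soliton. When $X$ is smooth, this soliton is the limit of the K\"ahler--Ricci flow, and $h(X)$ records the limit of Perelman's entropy.

To obtain a classification one has to know how this process behaves in families. That is posed as a goal in \cite[\S 1]{BLXZ}, and our first theorem carries it out. Let $\M$ be the stack of $\Q$-Fano varieties of a fixed dimension and volume. Let $\M_{\ge c}$ be the open substack where $h\ge c$, and let $\cZ_c$ be the stack of K-semistable pairs $(X,\xi)$ with $X\in\M$ and $h(X)=c$.

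\begin{mainA}[Theorem \ref{strata} + Theorem \ref{universal}]
Let $c$ be a value of $h$ on $\M$.
\begin{enumerate}
\item The varieties with $h=c$ are the points of a closed substack $\cS_c\subset\M_{\ge c}$, which is a $\Theta$-stratum with center $\cZ_c$. In particular, optimal degeneration is a morphism of stacks $\cS_c\to\cZ_c$.
\item The stack $\cZ_c$ has a separated good moduli space $M_c$, whose points are the $\Q$-Fano varieties in $\cS_c$ with K\"ahler--Ricci solitons. Every morphism from $\cS_c$ to an algebraic space factors uniquely through $\cS_c\to M_c$.
\item The morphism $\cS_c\to M_c$ sends a Fano manifold to the limit of its K\"ahler--Ricci flow.
\end{enumerate}
\end{mainA}

Thus the soliton limit is the universal algebraic invariant of \emph{all} Fano varieties with a given value of $h$. For the K\"ahler--Ricci flow, this is the counterpart of the Atiyah--Bott picture of the Yang--Mills flow.

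Our second theorem settles the first problem. The space of smooth solitons misses entire deformation classes.

\begin{mainB}[Theorem \ref{picard}]
For every even $k\ge18$ there is a deformation class of Fano manifolds of Picard number one and dimension $k(k+3)/2-1$ with the following properties. Every member is K-unstable and has no nontrivial $\C^*$-action. No member admits a K\"ahler--Ricci soliton. On every member, the normalized K\"ahler--Ricci flow has unbounded curvature and a singular limit.
\end{mainB}

Flows with singular limits were first found by Li--Tian--Zhu \cite{LTZ}, and Miao--Tian \cite{MT} found them on a family of threefolds. Those examples have Picard number at least two. Ours are divisors in odd symplectic Grassmannians, whose strong instability was computed by Hwang--Kim--Park \cite{HKP}.

Theorem A rests on the following statement.

\begin{keyobs}[Theorem \ref{key}]
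In a family of Fano varieties over a discrete valuation ring, restrict the filtration defined by a valuation to the special fibre. The restriction is dominated by the filtration of a valuation on that fibre. If the two have the same volume, then they are equal in every degree.
\end{keyobs}

Let us compare this with earlier methods. A different $\Theta$-stratification of $\M$, defined by the stability threshold and an $L^2$-norm, was constructed in \cite{BHLX, LXZ}. Its degenerations are test configurations, and they are extended over discrete valuation rings by the minimal model program. The optimal degenerations for the flow are in general irrational. The closest result to Theorem A(1) is Z.~Chen's theorem \cite{Che} on families of klt singularities with constant local volume. Odaka \cite{Oda} treats irrational degenerations in the moduli theory of Fano cones. Our argument instead extends sections from the special fibre by multiplier ideals, as in Siu's proof of the invariance of plurigenera, and it does not see whether the weights are rational. The asymptotic part of the Key Observation is related to the saturation of filtrations in \cite{BLQ}.

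The existence, uniqueness and finite generation theorems of \cite{HL, BLXZ, LXZ} are essential inputs. The good moduli space $M_c$ was announced in \cite[\S 1]{BLXZ}. We include a construction, following the outline of \cite{BX, ABHX}, because we need it and the Key Observation makes it short.

\begin{organ}
Section 2 collects the results that we quote. Section 3 proves the Key Observation. Section 4 proves Theorem A. Section 5 proves Theorem B and does not depend on Sections 3 and 4. Section 6 lists some questions that remain.
\end{organ}

\section{Optimal degenerations and K-stability}

\subsection{Filtrations}

Let $X$ be an $n$-dimensional $\Q$-Fano variety over an algebraically closed field of characteristic zero. Choose $r$ with $-rK_X$ Cartier, and put
\[ R(X)=\bigoplus_{m\ge0}R_m,\qquad R_m=H^0(X,-rmK_X). \]
A \emph{filtration} of $R(X)$ is indexed by $\mathbb R$ and is decreasing, left continuous, multiplicative and linearly bounded. We write $\F(f)=\max\{\lambda: f\in\F^\lambda R_m\}$, and $\lambda_{m,i}(\F)$ for the jumping numbers on $R_m$, counted with multiplicity.

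We write $\F\le\G$ if $\F(f)\le\G(f)$ for all $f$. Two such filtrations are \emph{asymptotically equal} if
\begin{equation}\label{asymp}
\sum_i\lambda_{m,i}(\G)-\sum_i\lambda_{m,i}(\F)=\int_{\mathbb R}\dim\frac{\G^\lambda R_m}{\F^\lambda R_m}\,d\lambda=o(m^{n+1}).
\end{equation}

A valuation $v$ with finite log discrepancy $A_X(v)$, possibly the trivial one, defines a filtration. We always normalize it by
\[ \F_v(f)=v(f)-rmA_X(v),\qquad f\in R_m. \]
Put
\[ H(\F)=\lim_{m\to\infty}\log\Big(\frac1{\dim R_m}\sum_i e^{-\lambda_{m,i}(\F)/rm}\Big),\qquad h(X)=\inf_vH(\F_v). \]
The number $H(\F_v)$ is the invariant $\tilde\beta(v)$ of \cite{HL, BLXZ}.

A torus $T$ acting on $X$ acts canonically on $R(X)$, with weight spaces $R_{m,\alpha}$. A real cocharacter $\xi$ of $T$ gives the grading by $\langle\alpha,\xi\rangle$, and so a filtration $\F_\xi$. For a $T$-invariant filtration $\F$, let $w_{m,\alpha}(\F)$ be the sum of its jumping numbers on $R_{m,\alpha}$, and put
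\[ E_\xi(\F)=\lim_{m\to\infty}m^{-n-1}\sum_\alpha e^{-\langle\alpha,\xi\rangle/rm}\,w_{m,\alpha}(\F). \]
If $\F\le\G$, then $H(\G)\le H(\F)$, and $E_\xi(\F)\le E_\xi(\G)$ when both are $T$-invariant. The exponentials involved are bounded above and away from zero. Hence equality in either inequality forces \eqref{asymp}.

A filtration $\F$ is \emph{special} if $\gr_\F R(X)\cong R(X_0)$ for a $\Q$-Fano variety $X_0$, with the grading of $\gr_\F$ given by a real cocharacter of a torus acting on $X_0$. We call $X_0$ the \emph{central fibre}. A special filtration is equal to $\F_v$ for a unique quasi-monomial valuation $v$; see \cite{HL}.

\subsection{Known results}

For a pair $(X,\xi)$, the torus $T$ is always the smallest one containing $\xi$. K-stability of pairs is the modified K-stability of \cite{Ino, HL}.

\begin{thm}[\cite{HL, BLXZ, LXZ}]\label{known}
\leavevmode
\begin{enumerate}
\item Exactly one valuation $v$ satisfies $H(\F_v)=h(X)$. The filtration $\F_v$, called \emph{optimal}, is special. Its central fibre $(X_0,\xi)$ is K-semistable.
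\item A pair $(X,\xi)$ is K-semistable if and only if $\F_\xi$ is optimal. In particular $h(X_0)=h(X)$ in (1).
\item Let $(X,\xi)$ be K-semistable and let $v$ be a $T$-invariant quasi-monomial valuation. Then $E_\xi(\F_v)\le0$. Equality holds if and only if $\F_v$ is special and its central fibre, with the vector induced by $\xi$, is K-semistable.
\item A K-semistable pair has a unique K-polystable special degeneration. Over $\C$, a pair is K-polystable if and only if it admits a K\"ahler--Ricci soliton.
\end{enumerate}
\end{thm}

For (1) and the last assertion of (4), see \cite[Theorems 1.2 and 1.3]{BLXZ}. In (3), speciality is the finite generation theorem of \cite[\S 5]{BLXZ} for valuations computing the weighted stability threshold. The K-semistability of the central fibre is in \cite{HL}.

\begin{thm}[\cite{CW, CSW, DS, HL}]\label{flow}
On a Fano manifold $X$, the normalized K\"ahler--Ricci flow converges in the Gromov--Hausdorff sense to a soliton on a $\Q$-Fano variety $X_\infty$. This variety is the K-polystable degeneration of the central fibre of the optimal filtration.
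\end{thm}

A \emph{family} of $\Q$-Fano varieties is a flat projective family satisfying Koll\'ar's condition. Over a reduced base, this means that the relative canonical divisor is $\Q$-Cartier \cite[Theorem 3.1]{Kol}.

\begin{thm}[{\cite[Theorem 1.4 and its proof]{BLXZ}}]\label{bounded}
The function $h$ is constructible and lower semicontinuous in families. Each $\M_{\ge c}$ is an algebraic stack of finite type.
\end{thm}

\section{Limits of valuative filtrations}

Let $O$ be a discrete valuation ring essentially of finite type over $\C$, with uniformizer $t$, fraction field $K$ and residue field $\kappa$. Let $X\to\Spec O$ be a family of $\Q$-Fano varieties with $-rK_{X/O}$ Cartier. The algebra
\[ \cR=\bigoplus_m H^0(X,-rmK_{X/O}) \]
is flat over $O$ and commutes with base change.

For a quasi-monomial valuation $v$ on the total space $X$, put
\begin{equation}\label{relative}
\F_v(f)=v(f)-rmA_{X,X_\kappa}(v),\qquad f\in\cR_m.
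\end{equation}
Let $\bar\F^\lambda\subset R(X_{\bar\kappa})$ be the span of the image of $\F_v^\lambda\cR$. We assume that $\bar\F$ is left continuous and linearly bounded. This will be evident in the applications.

\begin{thm}\label{key}
Let a torus $T$ act on $X$ over $O$, preserving $v$. There is a $T$-invariant quasi-monomial valuation $v_0$ on $X_{\bar\kappa}$ such that $\bar\F\le\F_{v_0}$. If $\bar\F$ and $\F_{v_0}$ are asymptotically equal, then $\bar\F=\F_{v_0}$.
\end{thm}

We work on the cone $\cC=\Spec\cR$. Its special fibre $C$ is klt, so the pair $(\cC,C)$ is plt. Fix $a\ge rA_{X,X_\kappa}(v)+1$. Let $u$ be the graded valuation of $\cR$ given by $u(f)=\F_v(f)+am$ on $\cR_m$.

A graded valuation of the form $f\mapsto v(f)+bm$ has log discrepancy $A_{X,X_\kappa}(v)+b/r$. Therefore
\begin{equation}\label{disc}
A_{\cC,C}(u)=a/r.
\end{equation}
Let $\fa_\lambda$ be the restriction to $C$ of the ideal $\{u\ge\lambda\}$. After extending scalars to $\bar\kappa$, it is $\bigoplus_m\bar\F^{\lambda-am}R_m$.

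\begin{lem}\label{extension}
For every integer $j>0$ and every rational $s>0$, the multiplier ideal satisfies
\[ \cJ(C;\fa_j^{\,s})\subset\fa_{sj-a/r}. \]
\end{lem}

\begin{proof}
This is the proof of the restriction theorem \cite[\S 9.5]{Laz}, with the valuation $u$ kept in view. The ideal $\mathfrak b=\{u\ge j\}$ contains $\cR_m$ for $m\ge j$, so it does not vanish along $C$. Take a log resolution $\mu:\tilde\cC\to\cC$ of $(\cC,C,\mathfrak b)$. Write $\mathfrak b\cO_{\tilde\cC}=\cO(-B)$, and let $\tilde C$ be the strict transform of $C$. Put
\[ D=\big\lceil K_{\tilde\cC}+\tilde C-\mu^*(K_\cC+C)-sB\big\rceil. \]
Since $\cC$ is affine and $-B$ is $\mu$-nef, the Kawamata--Viehweg theorem gives $H^1(D-\tilde C)=0$. Hence $H^0(D)$ surjects onto $H^0(D|_{\tilde C})=\cJ(C;\fa_j^{\,s})$.

An element $\tilde f\in H^0(D)$ belongs to $\cR$. The divisor
\[ \operatorname{div}\tilde f+K_{\tilde\cC}-\mu^*(K_\cC+C)-sB \]
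is bounded below by a simple normal crossing divisor with coefficients at least $-1$. It follows that
\[ u(\tilde f)+A_{\cC,C}(u)-s\,u(\mathfrak b)\ge0. \]
By \eqref{disc}, $u(\tilde f)\ge sj-a/r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Both sides of Lemma \ref{extension} commute with field extension, so we now work over $\bar\kappa$. Put
\[ \gamma=\lct(C;\fa_\bullet)=\sup_j j\cdot\lct(C;\fa_j). \]
As $1\notin\fa_\lambda$ for $\lambda>0$, the lemma gives $\gamma\le a/r$.

\emph{Step 1: construction of $v_0$.} By \cite[Theorem 1.1]{Xu}, a quasi-monomial valuation $w$ computes $\gamma$. We replace $w(f)$ by the minimum of the values of $w$ on the $T\times\Gm$-homogeneous components of $f$. This is again a quasi-monomial valuation. It has the same values on invariant ideals, and its log discrepancy is not larger. So we may take $w$ to be invariant.

Scale $w$ so that $w(\fa_\bullet)=1$. Then $A_C(w)=\gamma$, and $w\ge\lambda$ on $\fa_\lambda$. Write $w(f)=v_0(f)+bm$ for $f\in R_m$, where $v_0$ is a valuation on $X_{\bar\kappa}$. Since $\gamma=A(v_0)+b/r$, we have $w(f)=\F_{v_0}(f)+r\gamma m$. Thus
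\begin{equation}\label{dominate}
\bar\F(f)\le\F_{v_0}(f)-(a-r\gamma)m\le\F_{v_0}(f).
\end{equation}

Assume from now on that the two filtrations are asymptotically equal. Then \eqref{dominate} forces $\gamma=a/r$. Fix a nonzero $f\in R_m$ with $m>0$, and put $\lambda=w(f)>0$. We must show that $f\in\fa_\lambda$. Fix a small rational $\varepsilon>0$.

\emph{Step 2: for large $k$ there is a nonzero $g\in R_{\lfloor\varepsilon k\rfloor}$ with $f^kg\in\fa_{k(\lambda-\varepsilon)}$.} The space $f^kR_{\lfloor\varepsilon k\rfloor}$ lies in $\{w\ge k\lambda\}$. If there is no such $g$, it injects into $\{w\ge x\}/\fa_x$ for every $x\in[k(\lambda-\varepsilon),k\lambda]$. The integral in \eqref{asymp}, in degree $km+\lfloor\varepsilon k\rfloor$, is then at least $\varepsilon k\dim R_{\lfloor\varepsilon k\rfloor}$. This has order $k^{n+1}$, which is impossible for large $k$.

\emph{Step 3: $f$ lies in a multiplier ideal.} The $\alpha$-invariant of $X_{\bar\kappa}$ is positive. So there is a constant $C_0$ such that $w'(g)\le C_0\,d\,A_C(w')$ for all nonzero $g\in R_d$ and all divisorial valuations $w'$ centered on $C$.

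Take $k$ large, put $j_0=\lfloor k(\lambda-\varepsilon)\rfloor$, and let $j$ be a sufficiently divisible multiple of $j_0$. By Step 2 and the definition of $\gamma$, every such $w'$ satisfies
\begin{align*}
(\lambda-2\varepsilon)\,w'(\fa_j)/j&\le w'(f)+C_0\varepsilon A_C(w'),\\
(\gamma-\varepsilon)\,w'(\fa_j)/j&\le A_C(w').
\end{align*}
Multiply the second inequality by $1-(C_0+1)\varepsilon$ and add it to the first. We obtain $s\,w'(\fa_j)<w'(f)+A_C(w')$ for every positive rational $s$ with
\[ sj\le\lambda-2\varepsilon+\big(1-(C_0+1)\varepsilon\big)(\gamma-\varepsilon). \]
This says that $f\in\cJ(C;\fa_j^{\,s})$.

Since $\gamma=a/r$, Lemma \ref{extension} gives $f\in\fa_{\lambda-O(\varepsilon)}$. Let $\varepsilon\to0$. By left continuity, $f\in\fa_\lambda$.
\end{proof}

\begin{cor}\label{specialize}
Suppose that $h(X_{\bar K})=c\le h(X_{\bar\kappa})$, and that the optimal filtration $\F$ of $X_{\bar K}$ is defined over $K$. Then $h(X_{\bar\kappa})=c$. The filtration $\F\cap\cR$ restricts to the optimal filtration of $X_{\bar\kappa}$.
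\end{cor}

\begin{proof}
The filtration $\F\cap\cR$ has the form \eqref{relative}, for a valuation $v$ trivial on $K$. Its pieces are direct summands of the modules $\cR_m$, so $\bar\F$ has the same jumping numbers as $\F$. With $v_0$ as in Theorem \ref{key},
\[ c\le h(X_{\bar\kappa})\le H(\F_{v_0})\le H(\bar\F)=H(\F)=c. \]
Hence $\F_{v_0}$ is optimal and asymptotically equal to $\bar\F$. By Theorem \ref{key}, it is equal to $\bar\F$.
\end{proof}

\section{The stratification}

\subsection{The moduli stack}

Fix $c$. By Theorem \ref{bounded}, we can choose $r$ and $m_0$ so that, for every $X\in\M_{\ge c}$, the divisor $-rK_X$ is Cartier and $R(X)$ is generated in degree one with relations in degrees at most $m_0$. Only finitely many Hilbert functions occur. We treat each separately and put $N=\dim R_1$.

Families in $\M_{\ge c}$ together with a basis of the degree one part of their anticanonical algebra are parametrized by a scheme $W$. It is a $\Gm$-torsor over a locally closed subscheme of a Hilbert scheme. We have
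\[ \M_{\ge c}=[W/G],\qquad G=GL_N, \]
and $W$ embeds equivariantly in $\mathbb P(U)$ for some representation $U$ of $G$. A point $w\in W$ gives a variety $X_w$ with $R(X_w)=\Sym(\C^N)/I_w$. The stabilizer of $w$ is $\Aut(X_w)$.

\begin{lem}\label{fill}
Let $B$ be a regular two-dimensional scheme, essentially of finite type over $\C$, and let $0\in B$ be a point of codimension two. Let $\mathcal A$ be a graded $\cO_B$-algebra with locally free pieces of finite rank. Suppose that over $B\setminus0$ it is the anticanonical algebra of a family in $\M_{\ge c}$. Suppose also that its geometric fibre at $0$ is $R(X_0)$ for some $X_0\in\M_{\ge c}$. Then the family extends over $B$, with anticanonical algebra $\mathcal A$.
\end{lem}

\begin{proof}
By Nakayama's lemma, $\mathcal A$ is generated in degree one. The scheme $\Proj\mathcal A$ is flat over $B$ with normal fibres, so it is normal. The isomorphism $\cO(1)\cong\omega^{[-r]}$ is given outside a subset of codimension two, so it extends. Thus the relative canonical divisor is $\Q$-Cartier.
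\end{proof}

Let $\xi=(\xi_1\ge\dots\ge\xi_N)$ be a real cocharacter of the diagonal torus $D\subset G$, and let $T_\xi\subset D$ be the torus it generates. The weights of $T_\xi$ on $R(X_z)$ are locally constant for $z$ in the fixed scheme $W^{T_\xi}$, and hence so is $H(\F_\xi)$. Let $Z_\xi\subset W^{T_\xi}$ be the open and closed subscheme where $H(\F_\xi)=c$.

Since $h\ge c$ on $W$, the filtration $\F_\xi$ is optimal at each point of $Z_\xi$. By Theorem \ref{known}(2), the stack of K-semistable pairs with $h=c$ is
\[ \cZ_c=\coprod_\xi\,[Z_\xi/L_\xi], \]
where $L_\xi$ is the centralizer of $\xi$ in $G$.

This union is finite. Indeed, only finitely many subtori $D'\subset D$ occur as identity components of stabilizers of points of $W$. On each of the finitely many components of $W^{D'}$, the map $\xi\mapsto H(\F_\xi)$ is one fixed strictly convex function on the real cocharacters of $D'$. An optimal $\xi$ is its unique minimizer.

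\subsection{Construction of the strata}

Fix $\xi$ with $Z_\xi\neq\emptyset$. Choose an integral cocharacter $\rho$ of $T_\xi$ that orders the weights of $U$, and those of $\Sym^m\C^N$ for each $m\le m_0$, in the same way as $\xi$ does, including the equalities. Then $\rho$ and $\xi$ have the same fixed scheme in $W$, the same centralizer, and the same parabolic subgroup $P\subset G$.

Let $W^+$ be the attractor of $\rho$, whose $B$-points are the $\Gm$-equivariant maps $\A^1_B\to W$. Our sign convention is that limits correspond to associated graded rings. By \cite[\S 1.4]{Dri}, $W^+$ is a scheme of finite type, and $W^+\to W$ is a monomorphism. At a fixed point $z$, the tangent space of $W^+$ is the part of $T_zW$ of nonnegative weight.

Let $S_\xi\subset W^+$ be the open and closed subscheme where the limit lies in $Z_\xi$. Put
\[ \cS_c=\coprod_\xi\,[S_\xi/P]. \]
Taking the limit gives a morphism $\gr:\cS_c\to\cZ_c$, and the inclusions $Z_\xi\subset S_\xi$ give a section of it.

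The stack $\cS_c$ is a union of connected components of the stack of maps $[\A^1/\Gm]\to\M_{\ge c}$. To say that it is a \emph{$\Theta$-stratum} with center $\cZ_c$ is to say that $\cS_c\to\M_{\ge c}$ is a closed immersion \cite{Hal}.

The weights $\xi_i$ filter $\Sym(\C^N)$. Let $\F_{\xi,w}$ be the quotient filtration on $R(X_w)$. Its graded ring is defined by the initial ideal $\mathrm{in}_\xi I_w$.

\begin{lem}\label{points}
A geometric point $w\in W$ lies in $S_\xi$ if and only if $h(X_w)=c$ and $\F_{\xi,w}$ is optimal. Every $X\in\M_{\ge c}$ with $h(X)=c$ arises in this way for exactly one $\xi$.
\end{lem}

\begin{proof}
The ideals $\mathrm{in}_\xi I_w$ and $\mathrm{in}_\rho I_w$ have the same Hilbert function, and they agree in degrees at most $m_0$. So they are equal as soon as one of them is generated in those degrees.

Suppose $w\in S_\xi$, with limit $z$. Then $\mathrm{in}_\xi I_w=I_z$. Hence $\F_{\xi,w}$ is special and $H(\F_{\xi,w})=c\le h(X_w)$, so it is optimal.

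Conversely, let $h(X)=c$. The central fibre $X_0$ of the optimal filtration lies in $\M_{\ge c}$, so the graded ring is generated in degree one. The optimal filtration is therefore $\F_{\xi,w}$, where $w$ is any compatible ordered basis of $R_1$ and $\xi$ lists the jumping numbers on $R_1$.

The action of $T_\xi$ on $R_1(X_0)$ differs from the canonical one by a character that vanishes on $\xi$, so the two actions agree. Thus $X_0$ gives a point of $Z_\xi$. The Rees algebra of $\rho$ is a test configuration with central fibre $X_0$. On it, $\cO(1)$ and $\omega^{[-r]}$ agree away from the irreducible central fibre, and they have the same weight along it. So they agree everywhere, and $w\in S_\xi$.
\end{proof}

\begin{thm}\label{strata}
The morphism $\cS_c\to\M_{\ge c}$ is a closed immersion with image $\{h=c\}$.
\end{thm}

\begin{proof}
By Lemma \ref{points}, the image is $\{h=c\}$, and different $\xi$ have disjoint images. It remains to show that
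\[ \phi:G\times^PS_\xi\longrightarrow W \]
is a closed immersion. It is separated and of finite type. We check that it is injective on geometric points, unramified and proper.

\emph{Injectivity.} A point over $w$ is determined by a flag in $R_1(X_w)$. By Lemma \ref{points}, this is the flag of the optimal filtration, which is unique.

\emph{Unramifiedness.} The ramification locus is closed and $G$-invariant. If it is nonempty, taking a limit shows that it contains a point $z\in Z_\xi$. The tangent space of the source at $z$ is $\mathfrak g_{<0}\oplus(T_zW)_{\ge0}$, where $\mathfrak g=\operatorname{Lie}G$. So the kernel of $d\phi$ is $\mathfrak g_{<0}\cap\operatorname{Lie}\Aut(X_z)$. By uniqueness, $\Aut(X_z)$ preserves the optimal filtration, and hence lies in $P$. The kernel is therefore zero.

\emph{Properness.} We use the valuative criterion with rings $O$ as in Section 3. Since $G/P$ is proper, we may translate by an element of $G(O)$ and assume that $w\in W(O)$ and $w_K\in S_\xi(K)$. Let $\cR$ be the algebra of this family, and put $\F=\F_{\xi,w_K}\cap\cR$.

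The algebra $\gr_\F\cR$ is flat over $O$. By Corollary \ref{specialize}, its geometric special fibre is $R(X_0)$, where $X_0\in\M_{\ge c}$ is the optimal degeneration of $X_{\bar\kappa}$. By Nakayama's lemma, $\gr_\F\cR$ is generated in degree one, with relations in degrees at most $m_0$. Hence it is $\Sym(O^N)/\mathrm{in}_\xi I_w$, and $\mathrm{in}_\xi I_w\subset\mathrm{in}_\rho I_w$.

These two ideals agree over $K$, and the quotient by the first is torsion free. So they are equal. The Rees algebra of $\rho$ is thus flat over $\A^1_O$, with geometric fibre $R(X_0)$ at the closed point of the zero section. By Lemma \ref{fill}, it defines an equivariant map $\A^1_O\to W$. This is the required $O$-point of $S_\xi$.
\end{proof}

\subsection{The moduli space of a stratum}

\begin{prop}\label{good}
The stack $\cZ_c$ has a separated good moduli space $M_c$. Its points correspond to the K-polystable pairs in $\cZ_c$.
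\end{prop}

\begin{proof}
Each $[Z_\xi/L_\xi]$ is of finite type and has affine diagonal. By \cite[Theorem 5.4]{AHLH}, it suffices to prove $\Theta$-reductivity and S-completeness for rings $O$ as in Section 3; see also \cite[\S 2]{ABHX}. Everything below is equivariant for $T=T_\xi$.

We first note a consequence of Theorems \ref{key} and \ref{known}(3). Suppose that $(X_{\bar\kappa},\xi)$ lies in $\cZ_c$, and let $\bar\F$ be as in Section 3. Then
\[ E_\xi(\bar\F)\le E_\xi(\F_{v_0})\le0. \]
If $E_\xi(\bar\F)=0$, then $\bar\F=\F_{v_0}$, and this filtration is special with a K-semistable central fibre. That fibre has the same $T$-weights as $X_{\bar\kappa}$, so it lies in $\cZ_c$.

\emph{$\Theta$-reductivity.} We are given a family $X$ over $O$ in $\cZ_c$, and a special test configuration of $X_K$ with central fibre in $\cZ_c$. Its filtration $\F$ satisfies $E_\xi(\F)=0$. The restriction $\bar\F$ of $\F\cap\cR$ has the same jumping numbers as $\F$ on each weight space. So $E_\xi(\bar\F)=0$. By the observation above and Lemma \ref{fill}, the Rees algebra of $\F\cap\cR$ extends the family over $\A^1_O$.

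\emph{S-completeness.} We are given two families $X,X'$ over $O$ in $\cZ_c$, with an identification $X_K=X'_K$. Their algebras $\cR,\cR'$ are lattices in the same graded $K$-algebra. Take $v=\ord_{X'_\kappa}$. Comparing canonical divisors on a common resolution shows that \eqref{relative} becomes
\[ \F_v(f)=\max\{k:f\in t^k\cR'\}. \]
Choose a basis of $T$-eigenvectors $e_i$ of $\cR_m$ such that the elements $t^{-k_i}e_i$ form a basis of $\cR'_m$. The jumping numbers of $\bar\F$ are the $k_i$. Exchanging $X$ and $X'$ gives a filtration $\bar\F'$ with jumping numbers $-k_i$. Thus
\[ E_\xi(\bar\F)+E_\xi(\bar\F')=0. \]
Both terms are nonpositive, so both vanish.

The algebra $\bigoplus_k(\cR\cap t^k\cR')\sigma^{-k}$ is free over the regular ring $O[\sigma,\sigma']/(\sigma\sigma'-t)$, where $\sigma'=t\sigma^{-1}$. A basis is given by the elements $e_i\sigma^{-k_i}$. It restricts to the algebras of $X$ and $X'$ where $\sigma\ne0$ and $\sigma'\ne0$ respectively. Its geometric fibre at $\sigma=\sigma'=0$ is $\gr_{\bar\F}R(X_{\bar\kappa})$. The observation above and Lemma \ref{fill} give the required extension.

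Finally, the points of $M_c$ correspond to the closed points of $\cZ_c$. A point that is not closed specializes to a closed one through a map from $[\A^1/\Gm]$, by the Hilbert--Mumford lemma \cite[\S 3]{AHLH}. By Theorem \ref{known}(3) and (4), the closed points are therefore the K-polystable pairs.
\end{proof}

\begin{thm}\label{universal}
Every morphism from $\cS_c$ to an algebraic space factors uniquely through $\cS_c\to\cZ_c\to M_c$. The points of $M_c$ are the varieties in $\cS_c$ with K\"ahler--Ricci solitons. A Fano manifold $X\in\cS_c$ is sent to $X_\infty$.
\end{thm}

\begin{proof}
Let $\psi:\cS_c\to Y$ be a morphism to an algebraic space. The action of $\rho$ on $S_\xi$ extends to a map $\A^1\times S_\xi\to S_\xi$. Its composite with $\psi$ is invariant under scaling of $\A^1$. Good moduli spaces are universal for maps to algebraic spaces \cite[Theorem 6.6]{Alp}, so this composite factors through the projection to $S_\xi$.

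Comparing the values at $1$ and $0$ gives $\psi=\psi|_{\cZ_c}\circ\gr$. The same universal property shows that $\psi|_{\cZ_c}$ factors through $M_c$. The factorization is unique because $\gr$ has a section.

The other assertions follow from Proposition \ref{good}, Theorem \ref{known}(4), the uniqueness of solitons \cite{BW}, and Theorem \ref{flow}.
\end{proof}

\begin{cor}
Let $X\to B$ be a family of $\Q$-Fano varieties over a reduced scheme of finite type. The level sets $B_c=\{b:h(X_b)=c\}$ form a finite partition of $B$ into reduced locally closed subschemes. Over each $B_c$ the following hold.
\begin{enumerate}
\item The central fibres of the optimal degenerations form a family of K-semistable pairs.
\item The soliton limits are classified by a morphism $B_c\to M_c$.
\item The set of $b$ whose soliton limit is smooth is Zariski open.
\end{enumerate}
\end{cor}

\begin{proof}
The partition comes from Theorem \ref{bounded}. As $B_c$ is reduced, the map $B_c\to\M_{\ge c}$ factors through the closed substack $\cS_c$. This gives (1) and (2).

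The singular varieties form a closed substack of $\cZ_c$, and its image in $M_c$ is closed. A point of $M_c$ lies in this image exactly when its K-polystable representative is singular. This gives (3).
\end{proof}

\section{Fano manifolds of Picard number one}

The construction has two ingredients: a Hodge number that obstructs torus actions, and a very unstable ambient manifold.

\subsection{An obstruction to torus actions}

\begin{lem}\label{notorus}
Let $X$ be a Fano manifold of dimension $n\ge3$, Picard number one and index $\iota\ge3$. If $\C^*$ acts nontrivially on $X$, then $H^{n-1,1}(X)=0$.
\end{lem}

\begin{proof}
For a component $F$ of the fixed locus, let $\nu^\pm$ be the numbers of positive and negative normal weights. Let $X^\pm(F)$ be the two Bia\l ynicki-Birula cells. By \cite{BB, CS},
\[ H^{n-1,1}(X)\cong\bigoplus_FH^{n-1-\nu^+,\,1-\nu^+}(F). \]
A nonzero summand requires $\nu^+\le1$ and $\dim F\ge n-1-\nu^+$.

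Suppose first that $\dim F=n-1$. By Hodge symmetry and Serre duality, the summand has dimension $h^{0,n-2}(F)$. The divisor $F$ is ample, so the Lefschetz theorem gives $h^{0,n-2}(F)=h^{0,n-2}(X)=0$.

The remaining case is $\dim F=n-2$ and $\nu^+=\nu^-=1$. The summand is then $H^0(F,K_F)$. The closures $D^\pm$ of $X^\pm(F)$ are prime divisors, and they meet transversally along $F$.

Let $X^+(F_0)$ be the open cell. The ample divisor $D^+$ is disjoint from it, and hence from $F_0$. So $F_0$ is a point, and the open cell is an affine space. It follows that $\Pic X$ is freely generated by the prime divisors outside this cell. Therefore $D^+$ is the ample generator $H$ of $\Pic X$.

The same argument applies to $D^-$. By adjunction $K_F=(2-\iota)H|_F$, which has no sections.
\end{proof}

\subsection{Divisors in odd symplectic Grassmannians}

Give $\C^{2k+1}$ a skew form of rank $2k$, with kernel $\ell$. Let $Y\subset Gr(k,2k+1)$ be the variety of isotropic $k$-planes. It is a Fano manifold of dimension $k(k+3)/2$ and index $k+2$, and its Picard group is generated by the Pl\"ucker class $H$. Moreover $H^1(Y,T_Y)=0$; see \cite{Mih, PP}.

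\begin{thm}\label{picard}
Let $k\ge18$ be even and put $e=k/2+1$. Let $X'$ be a Fano manifold deformation equivalent to a smooth member of $|eH|$. Then $X'$ has Picard number one, and the following hold.
\begin{enumerate}
\item The stability threshold satisfies
\[ \delta(X')\le\frac{8}{k+2}\sqrt{\frac{k+1}\pi}<1. \]
\item The group $\Aut(X')$ contains no $\C^*$.
\item The manifold $X'$ admits no K\"ahler--Ricci soliton, and $(X',\xi)$ is not K-semistable for any $\xi$.
\item The normalized K\"ahler--Ricci flow on $X'$ has a singular limit and unbounded curvature.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X\in|eH|$ be general and put $n=\dim X$. By the Lefschetz theorem and adjunction, $\Pic X=\mathbb ZH$ and $-K_X=eH$.

\emph{Step 1: a divisor over $Y$.} Split $\C^{2k+1}=\C^{2k}\oplus\ell$. Let $\Lambda$ be the tautological bundle on the Lagrangian Grassmannian $LG$ of $\C^{2k}$, and put $L=\det\Lambda^*$. Let $\tilde Y\to LG$ be the bundle of hyperplanes in $\Lambda\oplus\ell$. These hyperplanes are isotropic, so there is a birational morphism $\tilde Y\to Y$.

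The hyperplanes containing $\ell$ form a divisor $E$, whose class is the tautological quotient line bundle. We have
\[ H=L+E,\qquad -K_{\tilde Y}=(k+2)L+(k+1)E=(k+2)H-E. \]
Hence $A_Y(E)=2$. By the Borel--Weil theorem,
\[ H^0(Y,mH)=\bigoplus_{j=0}^mH^0\big(LG,\Sym^{m-j}\Lambda\otimes L^m\big)=\bigoplus_{j=0}^mV_{(m,\dots,m,j)}, \]
a sum of irreducible representations of $Sp(2k)$. The $j$-th summand vanishes to order $j$ along $E$.

By Weyl's formula, the dimension of this summand is a function of $m$ times
\[ (j+1)\prod_{i=2}^{k}\big((m+i)^2-(j+1)^2\big). \]
The limiting distribution of $x=j/m$ therefore has density $2kx(1-x^2)^{k-1}$ on $[0,1]$. Its mean is
\[ s_k=\int_0^1(1-x^2)^k\,dx=I_{2k+1},\qquad\text{where } I_p=\int_0^{\pi/2}\cos^p\theta\,d\theta. \]
Since $I_{2k+1}^2\ge I_{2k+1}I_{2k+2}=\pi/(4k+4)$, we get
\[ s_k\ge\tfrac12\sqrt{\pi/(k+1)}. \]

\emph{Step 2: instability of $X$.} Let $\tilde X\subset\tilde Y$ be the preimage of $X$. By Bertini's theorem and adjunction, $E_X=E\cap\tilde X$ is a prime divisor over $X$ with $A_X(E_X)=2$.

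Let $w(m)$ be the sum of the orders along $E$ of a compatible basis of $H^0(Y,mH)$. By Step 1, this is a polynomial in $m$, asymptotic to $s_k\,m\,h^0(Y,mH)$. The equation of $X$ does not vanish on $E$, so multiplication by it preserves orders. The quotient filtration on
\[ H^0(X,mH)=H^0(Y,mH)/H^0(Y,(m-e)H) \]
thus has total weight $w(m)-w(m-e)$. It is dominated by the filtration of $\ord_{E_X}$.

The expected vanishing order of $H$ along $E_X$ is therefore at least $\frac{n+2}{n+1}s_k$. As $-K_X=eH$, we obtain
\[ \delta(X)\le\frac2{es_k}\le\frac8{k+2}\sqrt{\frac{k+1}\pi}. \]
The right side decreases with $k$, and it is less than $0.99$ at $k=18$.

\emph{Step 3: the whole deformation class.} Nakano's vanishing theorem gives
\[ H^2(Y,T_Y(-e))=H^2\big(Y,\Omega_Y^{\dim Y-1}(e)\big)=0. \]
Together with $H^1(Y,T_Y)=0$, this gives $H^1(X,T_Y|_X)=0$. So the Kodaira--Spencer map of $|eH|$ is surjective at $X$.

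The stack of Fano manifolds is smooth, so its connected components are irreducible. The general members of $|eH|$ are therefore dense in the component containing $X'$. Since $\min\{1,\delta\}$ is lower semicontinuous \cite{BLX}, assertion (1) follows.

\emph{Step 4: torus actions.} Let $S$ and $Q$ be the tautological bundles of $Gr(k,2k+1)$. The bundle
\[ T_{Gr}(-2)=\wedge^{k-1}S\otimes\wedge^kQ^* \]
is a subbundle of a trivial bundle. As $e\ge3$, it follows that $H^0(X,T_Y(-e)|_X)=0$. Since $T_X(-e)=\Omega_X^{n-1}$, twisting the normal sequence gives
\[ 0\to\Omega_X^{n-1}\to T_Y(-e)|_X\to\cO_X\to0. \]
Hence $H^{n-1,1}(X)\ne0$. The Picard number, the index and the Hodge numbers are deformation invariants of Fano manifolds. So Lemma \ref{notorus} applies to $X'$ and proves (2).

\emph{Step 5: conclusion.} A nonzero soliton vector generates a nontrivial torus. By (2), the only possible pair is $(X',0)$, and it is K-unstable by (1). This proves (3).

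By Theorem \ref{flow}, the limit $X'_\infty$ is obtained from $X'$ by two successive degenerations. If it were smooth, the intermediate variety would be smooth as well. Then $X'_\infty$ would belong to the same deformation class and admit a soliton, contradicting (3).

Finally, if the curvature were bounded, Perelman's estimates \cite{ST} and Hamilton's compactness theorem would give a smooth limit. This proves (4).
\end{proof}

\section{Discussions}

\subsection{On some examples}

The $G_2$-horospherical manifold in \cite[\S 5.1]{Ino} carries a non-Einstein soliton and deforms to a K\"ahler--Einstein manifold. The two lie in different strata. This is why a separated moduli space has to keep them apart.

The manifolds of Theorem \ref{picard} have no torus action, while the center of every stratum with $c<0$ has one. So these manifolds are seen by Theorem A only through singular solitons. Their stability thresholds tend to zero as $k\to\infty$.

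\subsection{Future studies}

We have not addressed the properness or projectivity of $M_c$. We have also not identified the soliton limits in Theorem \ref{picard}, and the smallest dimension obtained there, $188$, is unlikely to be optimal.

The morphism $\cS_c\to M_c$ identifies each variety with its soliton limit, as its universal property requires. To distinguish K-unstable varieties with the same limit, one has to pass to smaller substacks of $\cS_c$. The presentation $[S_\xi/P]$ suggests doing this by non-reductive geometric invariant theory.

\end{document}
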